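\documentclass{amsart}
\usepackage{amssymb,mathrsfs}

\newtheorem{Theorem}{Theorem}
\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Corollary}[Lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{Remark}[Lemma]{Remark}

\def\Q{\mathbb Q}\def\Z{\mathbb Z}\def\R{\mathbb R}\def\C{\mathbb C}
\def\A{\mathbb A}\def\O{\mathcal O}\def\cM{\mathcal M}\def\cC{\mathcal C}
\def\cD{\mathcal D}\def\cX{\mathcal X}\def\cZ{\mathcal Z}
\def\fa{\mathfrak a}\def\fb{\mathfrak b}\def\fc{\mathfrak c}
\def\fd{\mathfrak d}\def\ff{\mathfrak f}\def\fn{\mathfrak n}
\def\Qb{\overline{\Q}}\def\ov{\overline}\def\eps{\varepsilon}
\def\Nm{\mathrm N}\def\dR{\mathrm{dR}}
\def\tr{\operatorname{tr}}\def\covol{\operatorname{covol}}
\def\ord{\operatorname{ord}}\def\Gal{\operatorname{Gal}}
\def\SO{\mathrm{SO}}\def\GSpin{\mathrm{GSpin}}

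\begin{document}

\title[Integral special points]{Integral special points on orthogonal and
unitary Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By bounding sums of class number type from above, we prove that on an
orthogonal or unitary Shimura variety of any dimension only finitely many
special points are $S$-integral with respect to an ample special divisor in
general position at the boundary. The result is unconditional, and the CM
field, its degree and the order are unrestricted. It applies in a more
general form to all Humbert surfaces of large discriminant.
\end{abstract}
\maketitle

\section{Introduction}

Intersections of special cycles on Shimura varieties tend to be counted by
class numbers. The Hurwitz--Kronecker relation is the oldest instance, and
Guo and Yang \cite{GY} obtained another by intersecting Shimura curves with
Humbert surfaces. Over $\Z$, a special point is itself a curve, and it meets
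a special divisor above finitely many primes. The intersection number is
again a sum of this kind, as in the work of Gross and Zagier \cite{GZ} and
its generalizations \cite{BKY,AGHM}. The terms of such a sum count ideals of
given norm and often vanish. It is therefore not clear from the formulas that
the intersection is nonempty, still less that it leaves a given finite set
$S$ of primes.

On the $j$-line the answer is known. Habegger \cite{Hab} proved that only
finitely many singular moduli are units, and Bilu, Habegger and K\"uhne
\cite{BHK} and Li \cite{Li} proved that there are none. Herrero, Menares and
Rivera-Letelier \cite{HMR} proved that only finitely many singular moduli
differ from a given one by an $S$-unit; see \cite{Rod} for related work on
Shimura curves. These statements parallel Ih's conjecture on integral torsion
points \cite{BIR}. In higher dimension, Habegger and Pazuki \cite{HP} treated
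genus two curves with everywhere good reduction and with CM by the maximal
order of a cyclic quartic field containing a fixed real quadratic field. They
asked about $S$-integral analogues and about other Shimura varieties. Their
method needs the equidistribution of Galois orbits, which is why the real
field is fixed. In characteristic $p$, Jiang and Shankar \cite{JS} have an
$S$-integrality theorem in which a curve is fixed and the special divisor
varies.

In this paper, we treat all special points on orthogonal and unitary Shimura
varieties, without using their equidistribution. Let $F_0$ be a totally real
field. Let $V_X$ be a quadratic space over $F_0$ of signature $(r,2)$ at one
real place, or a Hermitian space over a CM extension of $F_0$ of signature
$(r,1)$ at one real place, and suppose that $V_X$ is positive definite at the
other places. Let $\cD_X$ be its symmetric domain, and let
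$X=\Gamma\backslash\cD_X$ with $\Gamma$ a sufficiently small neat arithmetic
group. A \emph{special divisor} $Z$ is a finite union of images of sets
$\cD_X\cap x^\perp$, where $x\in V_X$ has totally positive norm. Fix a number
field $K$ over which $X$ and the components of $Z$ are defined, and a finite
set $S$ of places of $K$ containing the infinite ones. A special point
$z\notin Z$ is \emph{$S$-integral} with respect to $Z$ if, in a fixed
integral model, the closures of $z$ and $Z$ do not meet outside $S$. A change
of model only changes $S$.

Let $\ov X$ be a smooth projective compactification of $X$ whose boundary is
a simple normal crossings divisor, possibly empty. A \emph{boundary stratum}
is a component of an intersection of boundary components.

\begin{Theorem}\label{thm:main}
Let $Z$ be a special divisor whose closure $\ov Z$ contains no boundary
stratum, and let $\Delta$ be an effective divisor with support $\ov Z$. Let
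$\Omega\subset X$ be an open set on which the linear system $|\Delta|$ has no
base points and defines a map with finite fibers. Then for every $S$, only
finitely many special points of $\Omega$ are $S$-integral with respect to
$Z$.

In particular, the $S$-integral special points are finite in number if
$\Delta$ is ample, and are not Zariski dense if $\Delta$ is big.
\end{Theorem}

We say that divisors $Z_i$ \emph{equidistribute} if their currents of
integration, divided by their volumes, converge to a multiple of the
invariant K\"ahler form. For example, the Hecke translates of a given divisor
do so \cite{COU}. If $X$ is compact, equidistributing divisors are eventually
ample, so Theorem \ref{thm:main} applies to them with $\Omega=X$. For the
orthogonal varieties over $\Q$, which include the moduli spaces of K3
surfaces, we have the following. It applies to the Hecke translates of any
holomorphic Borcherds product of positive weight \cite{Bor}.

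\begin{Theorem}\label{thm:forms}
Let $X$ be orthogonal, with $F_0=\Q$ and $r\ge3$. Let $\Psi_1,\Psi_2,\ldots$
be nonzero modular forms of positive weight whose divisors have special
support and equidistribute. There is an $i_0$ such that for all $i\ge i_0$
and all $S$, only finitely many special points are $S$-integral with respect
to $\operatorname{div}\Psi_i$.
\end{Theorem}

\begin{Corollary}\label{cor:Humbert}
Let $N\equiv0,1\bmod 4$ be larger than a certain absolute constant, and let
$S$ be any finite set of primes. Then all but finitely many principally
polarized abelian surfaces over $\Qb$ with complex multiplication have,
modulo some prime not above $S$, a Rosati invariant endomorphism of
discriminant $N$.
\end{Corollary}

These results come from a local statement that holds for every special
divisor. Let $h(z)$ be the maximum of $1$ and the Faltings height of the
Kuga--Satake variety of $z$. For a place $v$ of $K$, let $d_v(z,Z)$ be the
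$v$-adic distance from $z$ to $Z$. Both are defined in Section
\ref{sec:special}.

\begin{Theorem}\label{thm:local}
There is a constant $c=c(X)>0$ with the following property. For every special
divisor $Z$, place $v$ and $\eps>0$, every special point $z\notin Z$ and
every $0<\delta\le1$,
$$
\frac{\#\{z'\in O(z):d_v(z',Z)\le\delta\}}{\#O(z)}
\ll_{Z,v,\eps}e^{\eps h(z)}\delta^c,
$$
where $O(z)$ is the $\Gal(\Qb/K)$-orbit of $z$. Consequently
\begin{equation}\label{eq:average}
\frac1{\#O(z)}\sum_{z'\in O(z)}\log^+\frac1{d_v(z',Z)}
\le\eps h(z)+O_{Z,v,\eps}(1).
\end{equation}
\end{Theorem}

We now describe the method. The plan of comparing a lower bound for the
height with upper bounds for finitely many local terms is Habegger's
\cite{Hab}. The new ingredient is Proposition \ref{prop:mean}, an inequality
in the spirit of Siegel's mean value theorem for the Galois orbit of a
special point. The average number of lattice vectors in an ellipsoid unfolds,
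as in the Siegel--Weil formula, to a sum of class number type. We do not
evaluate this sum. We bound it, losing only a factor $D^\eps$ in terms of a
discriminant $D$, and the bound holds for arbitrary lattices. A conjugate
close to $Z$ carries an almost special vector. The multiples of this vector
then make a thin ellipsoid much fuller than average, so such conjugates are
rare. At finite places we use the lattices of special endomorphisms modulo
$p^k$, as in \cite{SSTT}. The height is computed in Proposition
\ref{prop:height} from the averaged Colmez formula.

\begin{Remark}
Our constants are ineffective, because we use the Brauer--Siegel theorem. We
prove nothing about divisors that are not special. Nor do we control the
accumulation of conjugates at the cusps, and for this reason Corollary
\ref{cor:Humbert} does not reach the Humbert surface of discriminant $1$
considered in \cite{HP}.
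\end{Remark}

\section{Special points and their Galois orbits}\label{sec:special}

In this section we place $X$ in a Shimura variety with good reduction
everywhere and recall the facts we need about it.

\subsection{Kuga--Satake varieties}

With the trace form, $V_X$ is a quadratic space over $\Q$ with exactly two
negative directions. Embed an even lattice of $V_X$ in an even unimodular
lattice $(L,q)$ of signature $(n,2)$, and put $V=L\otimes\Q$. Let $M$ be the
Shimura stack attached to $\GSpin(L)$. As $\Gamma$ is small, we obtain a
finite morphism $X\to M$, which we may assume defined over $K$. Over $\C$ it
is a totally geodesic immersion. The same holds for every embedding
$K\to\C$, since conjugates of special subvarieties are special.

A complex point $y$ of $M$ gives a lattice $L_y$ in the genus of $L$ and an
oriented negative plane $P\subset L_y\otimes\R$.

\begin{theorem}[{\cite{MP,KMP}; see \cite[Section 4]{AGHM}}]\label{thm:KS}
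The stack $M$ has a smooth model $\cM$ over $\Z$, to which all special points
extend. It carries an abelian scheme $A$ of dimension $g=2^{n+1}$, and
$H_1(A_y,\Z)$ is the Clifford algebra $C(L_y)$. The following hold.
\begin{enumerate}
\item Call an endomorphism of $A$ special if its $\ell$-adic and crystalline
realizations lie in the sheaves attached to $L$. Over a connected base this
can be tested at one geometric point. The special endomorphisms form a
positive definite lattice, with $x\circ x=q(x)$. For a complex point $y$ this
lattice is $L_y\cap P^\perp$.
\item Special endomorphisms with $q(x)=m$ are parametrized by a finite
unramified morphism $\cZ(m)\to\cM$.
\item The de Rham sheaf $V_\dR$ attached to $L$ is self-dual. It has an
isotropic line $\mathrm{Fil}^1$ as a local direct summand, and special
endomorphisms are orthogonal to $\mathrm{Fil}^1$.
\end{enumerate}
\end{theorem}

Each component of a special divisor is the image of a connected component of
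$X\times_M\cZ(m)$ for some $m$. For a special point $z\in X$ with image
$y\in M$, put $h(z)=\max(1,h_F(A_y))$, where $h_F$ is the stable Faltings
height.

For $v$ infinite, $d_v$ is the distance in the metric pulled back from
$M(\C)$. For $v\mid p$, let $\cX$ be the normalization of $\cM_{\O_K}$ in
$X$. Then $d_v(z,Z)$ is the infimum of the numbers $p^{-s}$, $s\ge0$, such
that $z$ is congruent modulo $p^s$ to a $\ov\Z_p$-point of $\cX$ lying on
$Z$.

\subsection{The discriminant of a special point}\label{sec:disc}

Let $y$ be special, and write $L=L_y$. Put $V_0=V\cap P^\perp$ and
$W=V_0^\perp$. By Zarhin \cite{Zar}, the Hodge endomorphisms of $W$ form a CM
field $E$, and $\dim_EW=1$. Let $F$ be its maximal real subfield,
$d=[F:\Q]$, and $\chi$ the quadratic character of $E/F$. Let $D_E$ and $D_F$
be the absolute discriminants, and put $\ff=D_E/D_F$. We identify $W$ with
$E$, so that $(w,w')=\tr_{E/\Q}(\xi w\ov w')$ for some $\xi\in F$. The plane
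$P$ is the component of $E\otimes\R$ at a place $\sigma_0$.

Let $\fa$ be the fractional ideal generated by the projection of $L$ to $W$.
Since $L$ is unimodular, $\fa^\vee\subset L\cap W\subset\fa$. Define
$$
\fc=(\xi\fa\ov\fa)^{-1},\qquad f=[\fa:\fa^\vee],\qquad
D=D(y)=\Nm_{E/\Q}\,\fc .
$$
If $\mathfrak D$ is the different of $E$, then
$\fa^\vee=\fc\mathfrak D^{-1}\fa$. Hence $\mathfrak D$ divides $\fc$, and
\begin{equation}\label{eq:D}
D=fD_E,\qquad f\fa\subset L\cap W,\qquad D\gg_n\ff^2 .
\end{equation}
For the last inequality, note that $\fc$ comes from $F$, whereas
$\mathfrak D$ has odd valuation at each odd prime ramified in $E/F$. So $D$
is divisible by $D_E\cdot\Nm(\operatorname{disc}E/F)=\ff^2$, up to a bounded
power of $2$.

\subsection{Packets}\label{sec:packets}

Let $T\subset\SO(V)$ be the norm one torus of $E/F$, acting trivially on
$V_0$. Give $[T]=T(\Q)\backslash T(\A_f)$ its Haar probability measure. For a
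lattice $\Lambda$ and $a\in T(\A_f)$, put
$a\Lambda=\Lambda_\Q\cap a\widehat\Lambda$.

We call the $\Gal(\Qb/\sigma_0E)$-orbit of $y$ its \emph{packet}. By Shimura
reciprocity, with a suitable normalization of the Artin map, an id\`ele $s$
of $E$ carries $(L,P)$ to $(aL,P)$ with $a=s/\ov s$. By Hilbert's Theorem 90,
$s\mapsto a$ maps onto $T(\A_f)$. Thus \emph{the uniform measure on the
packet corresponds to the Haar measure on $[T]$}. The full Galois orbit of
$y$ is a disjoint union of packets.

\section{A mean value inequality}\label{sec:mean}

In this section $E$ is any CM field of degree $2d$, and $V=V_0\oplus E$ is a
$\Q$-vector space on which $T$ acts through the second summand. Implied
constants depend only on $\dim V$ and $\eps$. We fix a Euclidean norm on
$V\otimes\R$ of the form
$$
\|x_0+w\|^2=\|x_0\|^2+\sum_{\sigma:F\to\R}b_\sigma\,\sigma(w\ov w),
\qquad b_\sigma>0.
$$
For a lattice $\Lambda$ of any rank, put
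$\theta(\Lambda)=\sum_{x\in\Lambda}e^{-\pi\|x\|^2}$. Minkowski's second
theorem gives
\begin{equation}\label{eq:theta}
\theta(\Lambda)\asymp\#\{x\in\Lambda:\|x\|\le\tfrac12\}
\asymp\max_{\Lambda'\subset\Lambda}\covol(\Lambda')^{-1},
\end{equation}
where $\Lambda'$ runs over sublattices of all ranks and $\covol(0)=1$.

Now let $\Lambda\subset V$ be of full rank. Write $\Lambda_0,\Lambda_E$ for
its intersections with $V_0,E$, and $\Lambda^0,\Lambda^E$ for its projections
to them. Put $\fa=\O_E\Lambda^E$, let $f$ be a positive integer with
$f\fa\subset\Lambda_E$, and set
$$
\cC=2fD_E\max\bigl(1,\covol(\fa)^{-1}\bigr).
$$

\begin{Proposition}\label{prop:mean}
We have
$$
\int_{[T]}\#\{x\in a\Lambda:\|x\|\le1\}\,da\ll
\cC^\eps\left(\theta(\Lambda_0)+
\frac{\theta(\Lambda^0)}{\covol(\Lambda_E)}\right).
$$
\end{Proposition}

\begin{proof}
The vectors in $V_0$ contribute $O(\theta(\Lambda_0))$, so consider
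$x=x_0+w$ with $w\ne0$. Put $t=w\ov w$, $\fn=\Nm_{E/F}\fa$ and
$B=\prod b_\sigma$. Then $\covol(\fa)\asymp B\,\Nm\fn\,\sqrt{D_E}$. If
$x\in a\Lambda$ and $\|x\|\le1$, then $t\in\fn$ and
$$
1\le\Nm(t\fn^{-1})\le(B\,\Nm\fn)^{-1}\ll\sqrt{D_E}/\covol(\fa).
$$
So we may assume $\covol(\fa)\ll\sqrt{D_E}$, and every $t$ that occurs has
$\Nm(t\fn^{-1})\le\cC^{O(1)}$.

Let $\Sigma$ be the set of primes dividing $2fD_E$. By Rankin's trick, the
number of integers, or of integral ideals of $F$, supported above $\Sigma$
and of norm at most $\cC^{O(1)}$ is $O(\cC^\eps)$. Also
$O(1)^{\#\Sigma}\ll\cC^\eps$.

\smallskip
\emph{Step 1: unfolding.} Normalize the measure on each $T(\Q_p)$ so that the
maximal compact subgroup has volume $1$. The class group of $T$ surjects onto
the group of ideal classes of the form $\fb/\ov\fb$. By the ambiguous class
number formula and the Brauer--Siegel theorem, the volume of $[T]$ in this
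normalization is therefore $\gg\cC^{-\eps}h_E/h_F\gg\cC^{-2\eps}\sqrt\ff$.

The group $T(\Q)$ acts freely on the vectors with $w\neq0$, and its orbits
are classified by $(x_0,t)$. So these vectors contribute
$$
\ll\cC^\eps\ff^{-1/2}\sum_{(x_0,t)}\prod_pI_p(x),\qquad
I_p(x)=\operatorname{vol}\{a\in T(\Q_p):x\in a\Lambda_p\}.
$$
The sum runs over the orbits with $x_0\in\Lambda^0$, $t\in\fn$ and
$\|x\|\le1$. For $p\notin\Sigma$ we have
$\Lambda_p=\Lambda_{0,p}\oplus\fa_p$, whence
$I_p(x)\le\prod_{\mathfrak p\mid p}(1+v_{\mathfrak p}(t\fn^{-1}))$. By the
divisor bound, $\prod_{p\notin\Sigma}I_p(x)\ll\cC^\eps$.

\smallskip
\emph{Step 2: local densities.} Let $p\in\Sigma$, and give $\fa_p$ and
$\fn_p$ volume $1$. Restrict the Haar measure of $E_p$ to the coset
$\{w:x_0+w\in\Lambda_p\}$ of $\Lambda_{E,p}$, and let $\nu_p(x_0,\cdot)$ be
the density of its image under $w\mapsto w\ov w$. On $E_p^\times$ the
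additive Haar measure is a constant times the product of $dt$ and the Haar
measure on the fibers. Evaluating the constant on the generators of $\fa_p$
shows that it is $\gg1$. Hence $I_p(x)\ll\nu_p(x_0,t)$.

Multiplication by $1+2pf\O_{F,p}$ preserves the coset, and every element of
$1+4pf\O_{F,p}$ is the square of an element of this group. So
$\nu_p(x_0,\cdot)$ is constant on $t(1+4pf\O_{F,p})$. It follows that
$\prod_{p\in\Sigma}\nu_p(x_0,\cdot)$ is constant on $t+Q\fn_\Sigma$ for some
integer $Q\le\cC^{O(1)}$ supported on $\Sigma$. There are $O(\cC^\eps)$ such
integers.

Let $\nu^Q(x_0,t)$ denote the mean of $\prod_{p\in\Sigma}\nu_p(x_0,\cdot)$
over $t+Q\fn_\Sigma$. Put $\varphi(x_0)=e^{-\pi\|x_0\|^2}$ and
$\psi(t)=\prod_\sigma\psi_0(b_\sigma\sigma(t))$. Here $\psi_0\ge0$ is a fixed
Schwartz function with $\psi_0\ge1$ on $[0,1]$ and with Fourier transform
supported in $[-1,1]$. By positivity, it suffices to bound
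$$
J=\ff^{-1/2}\sum_{x_0\in\Lambda^0}\sum_{t\in\fn}
\varphi(x_0)\psi(t)\nu^Q(x_0,t)
$$
for each $Q$.

\smallskip
\emph{Step 3: Poisson summation in $t$.} Let $\fd$ be the different of $F$,
and let $\mathbf e$ be the standard character of $\Q_\Sigma/\Z_\Sigma$. Since
$\sqrt\ff\cdot\Nm\fn\sqrt{D_F}\cdot B\asymp\covol(\fa)$, we get
\begin{equation}\label{eq:J}
J\ll\frac1{\covol(\fa)}
\sum_{\substack{\alpha\in(Q\fn\fd)^{-1}\\ |\sigma(\alpha)|\le b_\sigma}}
|G(\alpha)|,
\end{equation}
where
$$
G(\alpha)=\sum_{x_0\in\Lambda^0}\varphi(x_0)
\int_{w(x_0)+\Lambda_{E,\Sigma}}\mathbf e(\tr_{F/\Q}\alpha w\ov w)\,dw
$$
and $w(x_0)\in E$ is chosen so that $x_0+w(x_0)\in\Lambda$. We have
$G(0)=\theta(\Lambda^0)/[\fa:\Lambda_E]$, which gives the second term of the
proposition.

\smallskip
\emph{Step 4: the terms $\alpha\ne0$.} Let $\fb$ be the part of the ideal
$\alpha\fn\fd$ above $\Sigma$. We claim that
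\begin{equation}\label{eq:G}
|G(\alpha)|\le\frac{\Nm\fb\,\sqrt{D_E}}{D_F}\,\theta(\Lambda_0).
\end{equation}
Consider on $E_\Sigma$ the quadratic form
$q_\alpha(w)=\tr_{F/\Q}\alpha w\ov w$ and its bilinear form
$\langle w,w'\rangle=\tr_{E/\Q}\alpha w\ov w'$. The dual of $\fa$ is
$(\alpha\ov\fa\mathfrak D)^{-1}$. So $dw$ is $\Nm\fb\sqrt{D_E}/D_F$ times the
self-dual measure. For that measure, Weil's identity \cite{Weil} says that
$\int\Phi\,\mathbf e(q_\alpha)=\gamma\int\widehat\Phi\,\mathbf e(-q_\alpha)$
for all Schwartz functions $\Phi$, with $\gamma$ a fixed number of modulus
$1$. Applying it to the cosets $w(x_0)+\Lambda_{E,\Sigma}$ gives
$$
|G(\alpha)|\le\frac{\Nm\fb\,\sqrt{D_E}}{D_F}\;
\operatorname*{mean}_{u\in\Lambda_{E,\Sigma}^\vee}
\Bigl|\sum_{x_0\in\Lambda^0}\varphi(x_0)\,
\mathbf e(\langle u,w(x_0)\rangle)\Bigr|.
$$
As $u$ varies, $x_0\mapsto\mathbf e(\langle u,w(x_0)\rangle)$ runs uniformly
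over the characters of $\Lambda^0/\Lambda_0\simeq\Lambda^E/\Lambda_E$. Each
inner sum is positive, by Poisson summation for the Gaussian. So the absolute
values may be dropped, and the mean equals $\theta(\Lambda_0)$. This proves
\eqref{eq:G}.

The ideal $Q\fb$ is integral, is supported above $\Sigma$, and has norm at
most $Q^dB\,\Nm\fn\,D_F\le\cC^{O(1)}$. So there are $O(\cC^\eps)$
possibilities for $\fb$. Given $\fb$, the element $\alpha$ lies in the
fractional ideal $\mathfrak j=\fb(\fn\fd)^{-1}$. The box
$|\sigma(\alpha)|\le b_\sigma$ contains $O(B/\Nm\mathfrak j)$ nonzero
elements of $\mathfrak j$. Indeed, there are none if $B<\Nm\mathfrak j$.
Otherwise the box can be cut into $O(B/\Nm\mathfrak j)$ boxes of volume less
than $\Nm\mathfrak j$, each containing at most one element. The contribution
of $\fb$ to \eqref{eq:J} is thus
$$
\ll\frac1{\covol(\fa)}\cdot\frac{B\,\Nm\fn\,D_F}{\Nm\fb}\cdot
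\frac{\Nm\fb\,\sqrt{D_E}}{D_F}\,\theta(\Lambda_0)\asymp\theta(\Lambda_0).
$$
Summing over $\fb$ and $Q$ completes the proof.
\end{proof}

\begin{Corollary}\label{cor:short}
Let $R\ge1$. The set of $a\in[T]$ such that $a\Lambda$ contains a vector
$x\notin V_0$ with $\|x\|\le1/R$ has measure
$$
\ll\frac{\cC^\eps}R\Bigl(1+\max_{U\subset V_0}
\covol\bigl(\Lambda\cap(U\oplus E)\bigr)^{-1}\Bigr),
$$
where $U$ runs over rational subspaces.
\end{Corollary}

\begin{proof}
For such an $a$, consider the vectors $jx+x_0$ with $0\le j\le R/2$,
$x_0\in\Lambda_0$ and $\|x_0\|\le\frac12$. They are distinct vectors of
$a\Lambda$ in the unit ball, and by \eqref{eq:theta} there are
$\gg R\,\theta(\Lambda_0)$ of them. Now apply Proposition \ref{prop:mean},
using $\theta(\Lambda_0)\ge1$, \eqref{eq:theta}, and
$\covol(\Lambda^0\cap U)\covol(\Lambda_E)=\covol(\Lambda\cap(U\oplus E))$.
\end{proof}

\section{Heights of special points}

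In this section we return to the notation of Section \ref{sec:disc} and
compute $h_F(A_y)$. The effect of a non-maximal order on the Faltings height
was studied in \cite{NT} for elliptic curves, and by Mocz \cite{Mocz} using
$p$-adic Hodge theory. We use two known results.

Let $E^\sharp$ be the total reflex algebra of $E$. Its embeddings in $\Qb$
correspond to the $2^d$ CM types $\Phi$ of $E$, and those containing
$\sigma_0$ form a CM type $\Phi^\sharp$ of $E^\sharp$. By Colmez \cite{Col},
the Faltings height of an abelian variety with CM by a maximal order depends
only on the type.

\begin{theorem}[{\cite{AGHM,YZ}; for the first equality see
\cite[Section 9]{AGHM}}]\label{thm:Colmez}
We have
$$
h_F(E^\sharp,\Phi^\sharp)=\frac1{2d}\sum_\Phi h_F(E,\Phi)
=\frac{2^d}{2d}\left(\frac14\log\ff+\frac12\frac{L'}L(1,\chi)\right)+O_d(1).
$$
\end{theorem}

\begin{theorem}[{\cite{Far}}]\label{thm:HT}
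For a $p$-divisible group $\mathcal G$ over $\O_{\C_p}$, the cokernel of the
Hodge--Tate map $T_p\mathcal G^\vee\otimes\O_{\C_p}\to\omega_{\mathcal G}$ is
killed by $p^{2/(p-1)}$.
\end{theorem}

\begin{Proposition}\label{prop:height}
For every special point $y$,
$$
h_F(A_y)=\frac g{8d}\left(\log D+4\frac{L'}L(1,\chi)\right)
+O_n(\log\log10D).
$$
Moreover $\log D\ll_n\max(1,h_F(A_y))$.
\end{Proposition}

\begin{proof}
Fix a prime $p$, and let $v$ be the valuation of $\C_p$ with $v(p)=1$. For
$\sigma:E\to\C_p$, let $e_\sigma\in L\otimes\O_{\C_p}$ be a primitive vector
in the $\sigma$-eigenline of $W\otimes\C_p$, and put
$c_\sigma=(e_\sigma,e_{\ov\sigma})$. Let $u_\sigma$ be the idempotent of
$E\otimes\C_p$ belonging to $\sigma$. Since $L$ is self-dual, $su_\sigma$ is
integral if and only if $s\,\sigma(\xi)\,\ov\sigma(\fa)$ is. As
$(u_\sigma,u_{\ov\sigma})=\sigma(\xi)$, we obtain
\begin{equation}\label{eq:c}
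v(c_\sigma)=v(\sigma\fc).
\end{equation}

The elements $\pi_\sigma=e_\sigma e_{\ov\sigma}/c_\sigma$ of the Clifford
algebra are commuting idempotents with $\pi_\sigma+\pi_{\ov\sigma}=1$. The
products $\prod_{\sigma\in\Phi}\pi_\sigma$ span $E^\sharp\otimes\C_p$. In
this way $E^\sharp$ acts on $A=A_y$ up to isogeny, with type $\Phi^\sharp$,
and $H=H_1(A,\Q)$ is free of rank $\varrho=2g/2^d$ over $E^\sharp$.

Put $\Lambda_A=C(L)$ and $\Lambda_B=\O_{E^\sharp}\Lambda_A$, and let
$\phi:A\to B$ be the corresponding isogeny. By \eqref{eq:c} the $\pi_\sigma$
are integral when $p\nmid D$, so every prime factor of $\deg\phi$ divides
$D$. The variety $B$ is a product of $\varrho$ abelian varieties with CM of
type $(\O_{E^\sharp},\Phi^\sharp)$, so
\begin{equation}\label{eq:hB}
h_F(B)=\frac gd\left(\frac14\log\ff+\frac12\frac{L'}L(1,\chi)\right)+O(1).
\end{equation}

For a lattice $\Lambda\subset H$, let $\Lambda^\sigma$ be the intersection of
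$\Lambda\otimes\O_{\C_p}$ with the image of $\pi_\sigma$. Let
$\kappa_\sigma(\Lambda)$ be the valuation of the determinant of
$\Lambda^\sigma\oplus\Lambda^{\ov\sigma}\to\Lambda\otimes\O_{\C_p}$, and put
$$
\kappa(\Lambda)=\sum_p\frac{\log p}{2d}\sum_{\sigma:E\to\C_p}
\kappa_\sigma(\Lambda).
$$

\smallskip
\emph{Comparison of $A$ and $B$.} Let $i_\sigma$ be the valuation of the
determinant of $\Lambda_A^\sigma\to\Lambda_B^\sigma$. Then
$$
i_\sigma+i_{\ov\sigma}=v(\deg\phi)+\kappa_\sigma(\Lambda_A)
-\kappa_\sigma(\Lambda_B).
$$
Given $j:\Qb\to\C_p$, put $\sigma=j\sigma_0$. By Theorem \ref{thm:HT}, the
dual Hodge--Tate map embeds the Lie algebra of the good model of $A$ in
$\Lambda_A^\sigma$, with cokernel killed by $p^{2/(p-1)}$. The same holds for
$B$. So the determinant of $\phi$ on Lie algebras has valuation
$i_\sigma+O(1/p)$. As $j$ varies, $\sigma$ is uniformly distributed.
Faltings' isogeny formula \cite{Fal} now gives
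\begin{equation}\label{eq:compare}
h_F(A)-\tfrac12\kappa(\Lambda_A)=h_F(B)-\tfrac12\kappa(\Lambda_B)
+O\Bigl(\sum_{p\mid D}\frac{\log p}p\Bigr),
\end{equation}
and the error term is $O(\log\log10D)$.

\smallskip
\emph{The lattice $\Lambda_A$.} Write $C$ for $C(L)\otimes\O_{\C_p}$. The
vector $e_\sigma$ belongs to a hyperbolic pair. Hence
$\Lambda_A^\sigma=e_\sigma C$, and left multiplication by $e_\sigma$
identifies $C/e_\sigma C$ with $e_\sigma C$. So $\kappa_\sigma$ is the
valuation of the determinant of $e_\sigma:e_{\ov\sigma}C\to e_\sigma C$.
Composing this map with $e_{\ov\sigma}$ gives multiplication by $c_\sigma$ on
a module of rank $g$. Since $\kappa_\sigma=\kappa_{\ov\sigma}$, we get
$2\kappa_\sigma=g\,v(c_\sigma)$. By \eqref{eq:c},
\begin{equation}\label{eq:kA}
\kappa(\Lambda_A)=\frac g{4d}\log D.
\end{equation}

\smallskip
\emph{The lattice $\Lambda_B$.} The primes $p\le2d$ contribute $O(1)$. For
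$p>2d$ the inertia group $I$ acts tamely. Over the maximal unramified
extension of $\Z_p$, the ring $\O_{E^\sharp}$ is a product of rings generated
by $p^{1/e}$, one for each $I$-orbit of CM types, $e$ being the size of the
orbit. Suppose that $e_1$ members of an orbit contain $\sigma$. Then the
orbit contributes to $\kappa_\sigma(\O_{E^\sharp})$ the valuation of the
resultant of two complementary factors of $x^e-p$, which is $e_1(e-e_1)/e$.
Therefore
$$
\kappa_\sigma(\Lambda_B)=\varrho\sum_\Phi s_\Phi(1-s_\Phi),\qquad
s_\Phi=\frac{\#(\Phi\cap I\sigma)}{\#I\sigma}.
$$
The mean of $s_\Phi(1-s_\Phi)$ over all $\Phi$ is $\frac14$ if
$\ov\sigma\in I\sigma$, and is $\frac14(1-1/\#I\sigma)$ otherwise. Its mean
over $\sigma$ is thus $(d-k)/4d$, where $2k$ is the number of $I$-orbits of
embeddings that are not stable under conjugation. The formula for tame
discriminants gives $d-k=v(\ff)$. Hence
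\begin{equation}\label{eq:kB}
\kappa(\Lambda_B)=\frac g{2d}\log\ff+O(1).
\end{equation}
The first assertion follows from \eqref{eq:hB}--\eqref{eq:kB}.

\smallskip
\emph{The lower bound.} We use a positivity argument of the kind found in
\cite{Col2}. Let $L^*(s)$ be the completed $L$-function of $\chi$, whose
conductor is $\ff$. For real $s$, its logarithmic derivative is
$\sum\operatorname{Re}(s-\beta-i\gamma)^{-1}$, summed over the zeros. These
are symmetric under $\beta\mapsto1-\beta$. A symmetric pair contributes at
least $1/(1+\gamma^2)$ at $s=1$, and at most $3/(1+\gamma^2)$ at $s=2$. So
$$
\frac12\log\ff+\frac{L'}L(1,\chi)\ge\frac16\log\ff-O(1).
$$
With \eqref{eq:D}, this gives
$\log D+4\frac{L'}L(1,\chi)\ge\frac13\log D-O(1)$.
\end{proof}

\section{Intersections of special points with special divisors}

In this section we fix $m\ge1$ and bound the proportion of a packet that lies
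close to $\cZ(m)$. We then prove the theorems. Implied constants may depend
on $n$, $m$, $p$ and $\eps$.

\subsection{Infinite places}

For a complex point $y$, write $x=x^++x^-$ with $x^-\in P$ and $x^+\perp P$.
Let $|\cdot|$ be the Euclidean norm obtained by changing the sign of the
bilinear form on $P$.

\begin{Lemma}\label{lem:arch}
Let $y$ be special and $0<\delta\le1$. The proportion of points $y'$ in its
packet for which some $x\in L_{y'}\setminus V_0$ has $q(x)=m$ and
$|x^-|\le\delta$ is $\ll D^\eps\delta^{1/(n+2)}$.
\end{Lemma}

\begin{proof}
Such a vector has $|x^+|^2\le2m+1$. Put $R=\delta^{-2/(n+2)}$ and
$$
\|x\|^2=\frac{|x^+|^2+\delta^{-2}|x^-|^2}{(2m+2)R^2},
$$
so that $\|x\|\le1/R$. This norm has the form required in Section
\ref{sec:mean}. For $U\subset V_0$, the lattice $L\cap(U\oplus W)$ is
integral and nondegenerate, and its real span contains $P$. Its covolume is
therefore at least $1$ for $|\cdot|$, and is $\gg R^{-n-2}\delta^{-2}=1$ for
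$\|\cdot\|$. The covolume of $\fa$ for $|\cdot|$ is $f^{-1/2}$, so
$\cC\ll(D/\delta)^{O(1)}$ by \eqref{eq:D}. Now apply Corollary
\ref{cor:short} and Section \ref{sec:packets}.
\end{proof}

\subsection{Finite places}

Fix $\Qb\to\ov\Q_p$. Let $\O$ be the ring of integers of a sufficiently large
finite extension of the completion of $\Q_p^{\mathrm{ur}}$. For $k\ge2$, let
$\Lambda_k(y)$ be the lattice of special endomorphisms of $A_y$ over
$\O/p^k$. It has full rank in the space $V'$ of special quasi-endomorphisms
of the special fiber, and $V_0\subset V'$.

The ideal $(p^2)$ has topologically nilpotent divided powers. So the
crystalline realization gives an isometric embedding of $\Lambda_2(y)$ in the
$\O$-module $V_\dR$ of $y$. Let $\eta$ generate $\mathrm{Fil}^1$. By Theorem
\ref{thm:KS}(3),
\begin{equation}\label{eq:GM}
(x,\eta)\in p^k\O\qquad\text{for }x\in\Lambda_k(y).
\end{equation}
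If $x\in\Lambda_k(y)\cap V_0$, then a multiple of $x$ is an endomorphism of
$A_y$, so $x$ preserves the Hodge filtration. By the theorems of
Grothendieck--Messing and Serre--Tate, \emph{such an $x$ lifts to $A_y$}.

\begin{Lemma}\label{lem:padic}
Let $y$ be special and $k\ge2$. The proportion of points $y'$ in its packet
for which some $x\in\Lambda_k(y')\setminus V_0$ has $q(x)=m$ is
$\ll D^\eps p^{-k/(2n+5)}$.
\end{Lemma}

\begin{proof}
The preimage of $T$ in $\GSpin(V)$ acts on $A_y$ by quasi-isogenies. So $T$
acts on $V'$ by conjugation, and for $\ell\ne p$ the embedding
$V'\otimes\Q_\ell\to V\otimes\Q_\ell$ is equivariant. Since $W$ is an
irreducible representation of $T$ over $\Q$, either $V'=V_0$ or
$V'=V_0\oplus W'$ with $W'\simeq E$.

By weak approximation, every point $y'$ of the packet is obtained from an
id\`ele $s$ that is trivial at $p$. Then $A_{y'}$ is related to $A_y$ by a
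quasi-isogeny prime to $p$ that respects the realizations of $V$. A
quasi-endomorphism is an endomorphism exactly when it is integral at every
prime. Hence $\Lambda_k(y')=a\Lambda_k(y)$ with $a=s/\ov s$. Such id\`eles
are dense in the id\`ele class group modulo its identity component, and both
sides are locally constant up to isomorphism. So the proportion we want is
again a Haar measure on $[T]$. It is zero if $V'=V_0$, and we assume from now
on that $V'=V_0\oplus W'$. Write $\Lambda=\Lambda_k(y)$.

We first bound the covolumes. Let $U\subset V_0$, and let
$\Lambda_U=\Lambda\cap(U\oplus W')$. Since $\dim V'=n+2$, the space $V'$
spans $V_\dR[1/p]$. The vector $\eta$ is orthogonal to $V_0$, so it lies in
the span of $W'$. By \eqref{eq:GM}, $p^{-k}\eta$ lies in the dual of
$\Lambda_U\otimes\O$. Therefore
$\det(\Lambda_U)p^{-k}\eta\in\Lambda_U\otimes\O\subset V_\dR$, where $\det$
is the Gram determinant. As $\eta$ is primitive,
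\begin{equation}\label{eq:det}
\det\Lambda_U\ge p^k .
\end{equation}

We next bound $\cC$. Choose a generator $\beta\in\O_E$ of $E$ with
$\ov\beta=-\beta$ and with all conjugates $\ll D_E^{O(1)}$. By \eqref{eq:D},
$f\beta$, extended by zero on $V_0$, is a skew endomorphism of $L$. It thus
lies in $\bigwedge^2L$ and defines an element of $C(L)$, which is an
endomorphism of $A_y$. The commutator with this endomorphism preserves
$\Lambda$. It acts as $2f\beta$ on $W'$ and as zero on $V_0$. The ideal of
$\Z[2f\beta]$ generated by $2f\beta$ has index $f'\ll D^{O(1)}$ in $\O_E$.
Hence the fractional ideal $\fa'$ generated by the projection of $\Lambda$ to
$W'$ satisfies $f'\fa'\subset\Lambda\cap W'$.

Now put $R=p^{k/(2n+4)}$ and $\|x\|^2=q(x)/mR^2$. By \eqref{eq:det},
$\covol(\Lambda_U)\gg R^{-n-2}p^{k/2}=1$ for all $U$. In particular
$\covol(\fa')\gg f'^{-2d}$, so $\cC\ll D^{O(1)}$. The lemma follows from
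Corollary \ref{cor:short}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:local}}

We may assume that $Z$ is the image of a connected component $Y$ of
$X\times_M\cZ(m)$, and that $\delta$ is smaller than a constant depending on
$Z$ and $v$. Let $z\notin Z$ be special, with image $y$ in $M$, and suppose
that $d_v(z,Z)\le\delta$.

Let $v$ be infinite. Transport the special endomorphism of a nearby point of
$Y$ along a short path to $z$. This gives $x\in L_y$ with $q(x)=m$ and
$|x^-|\ll\delta$. If $x$ were in $V_0$, then the lifts of both points to the
symmetric domain of $X$ would lie on $x^\perp$. This locus is totally
geodesic, hence connected, so we would have $(z,x)\in Y$ and $z\in Z$. Thus
$x\notin V_0$.

Let $v\mid p$, and put $k=\lfloor\log_p(1/\delta)\rfloor-1$. Then $z$ is
congruent modulo $p^k$ to the image of an integral point of $Y$. This gives
$x\in\Lambda_k(y)$ with $q(x)=m$. If $x$ were in $V_0$, it would lift, and
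$(z,x)$ would be a point of $\cX\times_\cM\cZ(m)$ congruent modulo $p^k$ to a
point of $Y$. The characteristic function of $Y$ on the generic fiber extends
to a regular function after multiplication by a fixed power of $p$. For large
$k$ it therefore takes the same value at both points, and again $z\in Z$.
Thus $x\notin V_0$.

Apply this to each point of $O(z)$. The image of $O(z)$ makes up at least a
proportion $1/[K:\Q]$ of the $\Gal(\Qb/\Q)$-orbit of $y$, which is a disjoint
union of packets. The Faltings height is Galois invariant. So by Proposition
\ref{prop:height}, every one of these packets has $\log D\ll h(z)$. Lemmas
\ref{lem:arch} and \ref{lem:padic} now give the first assertion, with
$c=1/(2n+5)$. Finally, the left side of \eqref{eq:average} is at most
$$
\int_0^\infty\min\bigl(1,O(e^{\eps h(z)-cs})\bigr)\,ds
\le\frac\eps c\,h(z)+O(1).\eqno\qed
$$

\subsection{Proof of Theorem \ref{thm:main}}

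Enlarge $K$ so that $\ov X$ and $\Delta$ are defined over it. Let $\lambda_v$
be local Weil functions for $\Delta$, and let $h_\Delta$ be the associated
height. We claim that at special points
\begin{equation}\label{eq:Weil}
\lambda_v(z)\ll1+\log^+\frac1{d_v(z,Z)}.
\end{equation}

Let $v\mid p$. Special points lie in $\cX(\ov\Z_p)$. On this set,
$\lambda_v$ is at most $O(1)$ plus a constant times the largest $s$ for which
$z\bmod p^s$ lies on the closure of $Z$. By Greenberg's theorem for the
henselian ring $\ov\Z_p$ \cite{MB}, applied in \'etale charts, this $s$ is
$\ll1+\log^+(1/d_v(z,Z))$.

Let $v$ be infinite. By compactness it suffices to work near a point
$b\in\ov Z$. Let $\phi$ be a local equation for $\Delta$. By hypothesis,
$\phi$ does not vanish identically on the stratum through $b$, which is $X$
itself if $b\in X$. So there is a coordinate $\zeta$ along this stratum in
which $\phi$ is a unit times a Weierstrass polynomial, of degree $e$, say.
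For $z\in X$ near $b$, the $\zeta$-disc through $z$ lies in $X$. It contains
a point of $Z$ at Euclidean distance $\ll|\phi(z)|^{1/e}$ from $z$. By the
Schwarz lemma, $d_v(z,Z)\ll|\phi(z)|^{1/e}$. This proves \eqref{eq:Weil}.

Now let $z\in\Omega$ be special and $S$-integral. After enlarging $S$
independently of $z$, only the places in $S$ contribute to $h_\Delta(z)$. By
\eqref{eq:Weil} and \eqref{eq:average},
$$
h_\Delta(z)\le\eps h(z)+O_\eps(1)\qquad\text{for every }\eps>0.
$$
On the other hand, let $h_0\geq 1$ be a Weil height for an ample divisor on
$\ov X$. Then $h\ll h_0$ on $X$ by \cite{Fal}, and $h_0\ll h_\Delta+O(1)$ on
$\Omega$ by the hypothesis on $|\Delta|$. Taking $\eps$ small, we find that
$h_0(z)$ and $h(z)$ are bounded.

By Proposition \ref{prop:height}, $D$ is bounded, so there are finitely many
possibilities for $(E,f)$. By \eqref{eq:D}, the units $a\in T(\A_f)$ with
$a\equiv1\bmod f$ stabilize $\widehat L$. Hence the image of $z$ in the
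Shimura variety of $\SO(L)$ has bounded degree, and so does $z$. Northcott's
theorem gives the finiteness. The last two assertions follow on replacing
$\Delta$ by a multiple. \qed

\subsection{Proof of Theorem \ref{thm:forms} and Corollary
\ref{cor:Humbert}}

Let $k_i$ be the weight of $\Psi_i$. For a suitable weight $w$, fix modular
forms $F_j$ that embed the Baily--Borel compactification of $X$, and cusp
forms $\Xi_l$ without common zero on $X$. Let $\|\cdot\|$ be the Petersson
norm and $\omega$ its Chern form.

We first show that, after rescaling the $\Psi_i$,
\begin{equation}\label{eq:limit}
k_i^{-1}\log\|\Psi_i\|\to0\quad\text{in }L^1_{\mathrm{loc}}(X).
\end{equation}
The functions $k_i^{-1}\log|\Psi_i|-(2w)^{-1}\log\sum_j|F_j|^2$ are
quasi-plurisubharmonic on a fixed smooth compactification, with respect to a
fixed form. Normalized to have supremum $0$, they form a relatively compact
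set in $L^1$. Let $\phi$ be a limit point of the functions in
\eqref{eq:limit}. By the Poincar\'e--Lelong formula and equidistribution,
$dd^c\phi$ is a constant multiple of $\omega$. In particular $\phi$ is
smooth. As $r\ge3$, the Baily--Borel boundary has codimension at least $2$,
so any two points of $X$ lie on an irreducible complete curve in $X$.
Restricting to such curves shows that the multiple is $0$ and that $\phi$ is
constant. This gives \eqref{eq:limit}.

At each zero-dimensional cusp, $\cD_X$ is a tube over a cone, and modular
forms have Fourier expansions
$\Psi=\sum_\mu c(\mu)e^{2\pi i(\mu,x+iy)}$. We choose the sign of the
Lorentzian form so that it is positive on the cone. For $u$ in the closed
cone, put $\ord_u\Psi=\inf\{(\mu,u):c(\mu)\ne0\}$. The boundary divisors of a
toroidal compactification correspond to rays $u$, and $\ord_u$ is
proportional to the order of vanishing along them. Up to $\Gamma$, all
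rational rays lie in finitely many closed rational polyhedral cones
\cite{AMRT}. Let $u$ range over the unit vectors of these cones. A cusp form
has positive order on each generator of a cone, so there is a $c_0>0$ with
$\ord_u\Xi_l\ge c_0$ for all $u$ and $l$.

Let $N_i(y)$ be the mean of $k_i^{-1}\log|\Psi_i(x+iy)|$ over $x$. This is a
convex function of $y$. By \eqref{eq:limit} it converges to
$-\frac12\log(y,y)$ plus a constant, and by convexity the convergence is
locally uniform. Fix $y_0$ in the open cone. The Fourier expansion gives
$N_i(y_0+tu)\le-2\pi t\,k_i^{-1}\ord_u\Psi_i+O_i(1)$ for $t\ge0$. By
convexity again, for each fixed $t\ge2$,
$$
\frac{2\pi\ord_u\Psi_i}{k_i}\le\frac{N_i(y_0)-N_i(y_0+tu)}t
\le O\Bigl(\frac{\log t}t\Bigr)+o(1)\qquad(i\to\infty),
$$
uniformly in $u$. Hence there is an $i_0$ such that
\begin{equation}\label{eq:ord}
2w\ord_u\Psi_i\le k_i\ord_u\Xi_l\qquad\text{for all $i\ge i_0$, all $u$ and
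all $l$.}
\end{equation}

Fix $i\ge i_0$. On each rational polyhedral cone, $\ord_u\Psi_i$ is a minimum
of finitely many linear forms, by Dickson's lemma. Choose a smooth projective
toroidal compactification $\ov X$ with simple normal crossings boundary, fine
enough that $\ord_u\Psi_i$ is linear on each cone of the fan. Near each
stratum, $\Psi_i$ is then a monomial times a function that does not vanish
identically on the stratum. So the closure $\Delta_i$ of
$\operatorname{div}\Psi_i$ contains no boundary stratum.

By \eqref{eq:ord}, the rational functions $(\Xi_lF_j)^{k_i}/\Psi_i^{2w}$ have
no poles along the boundary. They are therefore sections of
$\O(2w\Delta_i)$. These sections have no common zero on $X$, and they define
a map with finite fibers on $X$, because the $F_j$ do. Theorem \ref{thm:main}
with $\Delta=2w\Delta_i$ and $\Omega=X$ gives Theorem \ref{thm:forms}.

For Corollary \ref{cor:Humbert}, take for $X$ a sufficiently deep congruence
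cover of the Siegel modular threefold. By van der Geer's theorem
\cite[Corollary 8.2]{vdG} and M\"obius inversion, a multiple of the Humbert
surface $H_N$ is the divisor of a modular form $\Psi_N$. The surfaces $H_N$
equidistribute as $N\to\infty$. This follows from \cite{CU}, since
$\SO(2,2)^\circ$ is a maximal connected subgroup of $\SO(3,2)$. So Theorem
\ref{thm:forms} applies for large $N$. If a reduction of a principally
polarized abelian surface lies on the closure of $H_N$, then it has a Rosati
invariant endomorphism of discriminant $N$. The corollary follows. \qed

\end{document}
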